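\documentclass[11pt]{article}
\usepackage{amsfonts, amssymb, amsthm, amsmath, hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Qp}{\bQ_p}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}^+}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ind}{\mathrm{ind}\>}
\newcommand{\br}[1]{\overline{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Slopes and reductions of crystalline representations via Horn's inequalities}
\author{Claude}
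\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a large slope theorem for crystalline representations of any dimension, over any $p$-adic field and for every prime $p$. Gouv\^ea's interval $[0,\frac{k-1}{p+1}]$ is replaced by a polytope cut out by Horn's inequalities for the eigenvalues of a sum of Hermitian matrices. If the slopes of a representation are further from this polytope than a multiple of the logarithm of the weights, then it is congruent to a crystalline representation of the same weights with a vanishing Hecke eigenvalue. For regular weights and tamely ramified fields, the polytope is optimal for congruences modulo powers of $p$. We also compute the reductions of semi-stable representations of $G_{\Qp}$ of any dimension on explicit polydiscs.
\end{abstract}

\section{Introduction}

Let $p$ be any prime, and let $v$ be the valuation on $\br{\bQ}_p$ with $v(p)=1$. Consider the two-dimensional crystalline representations $V_{k,a_p}$ and semi-stable representations $V_{k,\cL}$ of $G_{\Qp}$ with Hodge--Tate weights $(0,k-1)$. In both families the semi-simplified reduction is $\ind\omega_2^{k-1}$ once the parameter is extreme enough, and one wants to know where this behaviour starts.

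For $V_{k,\cL}$, Bergdall--Levin--Liu \cite{BLL23} showed that $v(\cL)<2-k/2-v((k-2)!)$ suffices. Chitrao--Ghate \cite{CG26} showed that $v(\cL)<1-k/2$ suffices for $k\in[p+5,2p]\cup[2p+6,3p+1]$ and $p\geq5$, so the earlier bound is not optimal. For $V_{k,a_p}$, it suffices that $v(a_p)$ exceed $\lfloor\frac{k-2}{p-1}\rfloor$ \cite{BLZ04}, or $\lfloor\frac{k-1}{p}\rfloor$ \cite{BL22}, or, if $p>3$ and $p+1\nmid k-1$, the number $\lfloor\frac{k-1}{p+1}\rfloor+\lfloor\log_p(k-1)\rfloor$ \cite{Ars}. The constant $\frac1{p+1}$ was found experimentally by Gouv\^ea \cite{Gou01}, and the work of Liu--Truong--Xiao--Zhao \cite{LTXZ} shows that it is the right one for $p\geq11$. Bergdall--Pollack \cite[\S1.2]{BP} ask for a conceptual explanation of it. Beyond $\GL_2(\Qp)$, the large slope results that we know of concern particular families \cite{Dou10, Guz, Liu21}.

In this paper, we find the analogue of Gouv\^ea's bound in every dimension and over every $p$-adic field. The constant $\frac1{p+1}$ turns out to come from the triangle inequality.

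Let $K/\Qp$ be finite, with ramification index $e$, residue degree $f$ and maximal unramified subfield $K_0$. Let $E/\Qp$ be a finite coefficient field, which we enlarge whenever necessary. Fix $\iota_0:K_0\to E$. For $i\in\bZ/f$, put $\iota_i=\iota_0\circ\mathrm{Frob}^i$, and let $\Sigma_i$ be the set of the $e$ embeddings $\tau:K\to E$ extending $\iota_i$. Fix $n,h\geq2$. A \emph{weight} $\mu$ is a family of integers $0\leq\mu_{\tau,1}\leq\dots\leq\mu_{\tau,n}\leq h$. A \emph{crystalline lattice of weight $\mu$} is a stable $\cO_E$-lattice $T$ in a crystalline representation $V$ of $G_K$ with these labelled Hodge--Tate weights. The cyclotomic character has weight $1$. Write $D(V)=D_{\mathrm{cris}}(V^*)=\bigoplus_iD_i$, and put
\[
a_j(T)=\tr\big(\textstyle\bigwedge^j\varphi^f\mid\bigwedge^jD_0\big).
\]
Up to normalization, these are the spherical Hecke eigenvalues attached to $V$. The \emph{slopes} $\nu(T)=(\nu_1\leq\dots\leq\nu_n)$ are the valuations of the eigenvalues of $\varphi^f$ on $D_0$.

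Let $\widetilde\cH(\mu)$ be the set of families $(\lambda_i)_{i\in\bZ/f}$ of non-decreasing vectors in $\bR^n$ with the following property: for each $i$, there are Hermitian matrices $M',M,M_\tau$ with spectra $\lambda_{i+1},\lambda_i,\mu_\tau$ such that
\[
pM'-M=\frac{p-1}{e}\sum_{\tau\in\Sigma_i}M_\tau .
\]
We call $\cH(\mu)=\{\sum_i\lambda_i:(\lambda_i)\in\widetilde\cH(\mu)\}$ the \emph{Horn polytope} of $\mu$. It lies in a hyperplane on which $\nu_1+\dots+\nu_n$ is constant. Throughout, $C$ and the constants implied by $O(\cdot)$ depend only on $n$ and $K$. In particular, they do not depend on $E$.

\begin{theorem}\label{Horn bound}
There is a constant $C$ with the following property. Let $T$ be a crystalline lattice of weight $\mu$, and let $m\geq1$ be an integer.
\begin{enumerate}
\item $T$ is congruent modulo $p^m$ to a crystalline lattice of weight $\mu$ whose slopes are within distance $C(m+\log h)$ of $\cH(\mu)$.
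\item If $\nu(T)$ is not itself within this distance of $\cH(\mu)$, then $T$ is congruent modulo $p^m$ to a crystalline lattice $T'$ of weight $\mu$ with $a_j(T')=0$ for some $1\leq j\leq n-1$.
\end{enumerate}
\end{theorem}

So, unless a mod $p$ representation lifts to one of the hypersurfaces $a_j=0$, all its crystalline lifts of weight $\mu$ have slopes within $O(\log h)$ of $\cH(\mu)$. Here are three examples.
\begin{itemize}
\item Let $K=\Qp$, $\mu=(0,k-1)$ and $s=\nu_2-\nu_1$. Then $\nu\in\cH(\mu)$ says that $s$, $ps$ and $(p-1)(k-1)$ are the sides of a triangle. This is equivalent to $0\leq\nu_1\leq\frac{k-1}{p+1}$.
\item Let $K$ be unramified and $n=2$, with weights $(0,h_i)$. Adding $f$ triangle inequalities gives $\nu_1\leq\frac1{p+1}\sum_ih_i$ on $\cH(\mu)$.
\item Let $K=\Qp$, $\mu=(0,a,2a)$ and $\nu=(x,a+y-x,2a-y)$. Then $\cH(\mu)$ is the hexagon
\[
x,y\geq0,\quad (p+1)x-py\leq a,\quad (p+1)y-px\leq a,\quad px+y\leq2a,\quad x+py\leq2a .
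\]
Weak admissibility alone allows $x=y=a$.
\end{itemize}

Our second theorem shows that, when $m$ is a suitable multiple of $\log h$, the polytope cannot be shrunk by more than $O(\log h)$ in either part of Theorem~\ref{Horn bound}. We call $\mu$ \emph{regular} if each $\mu_\tau$ has distinct entries.

\begin{theorem}\label{Sharpness}
Assume that $p\nmid e$. There is a constant $C$ with the following property. Let $\mu$ be regular, and let $\nu\in\bQ^n$ lie in the relative interior of $\cH(\mu)$. Then there is a crystalline lattice $T$ of weight $\mu$ such that, for $m\geq C\log h$, every crystalline lattice $T'$ of weight $\mu$ congruent to $T$ modulo $p^m$ satisfies
\[
v(a_j(T'))=\nu_1+\dots+\nu_j\qquad(1\leq j\leq n).
\]
In particular, all these lattices have slopes $\nu$.
\end{theorem}

We do not prove optimality for $m=1$ or for wildly ramified $K$, and we make no claim about the distribution of automorphic slopes inside the polytope.

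Near an induced representation the method computes the reduction, and it allows a monodromy operator. The valuation of a matrix means the least valuation of its entries.

\begin{theorem}\label{Explicit}
Let $K=\Qp$. Let $k_l\in[0,h]$, for $l\in\bZ/n$, be integers in any order. Let $c_l\in E$ satisfy
\[
v(c_l)=\frac{k_l+pk_{l+1}+\dots+p^{n-1}k_{l+n-1}}{1+p+\dots+p^{n-1}}.
\]
Let $D$ be a filtered $(\varphi,N)$-module with a basis $(x_l)$ in which
\begin{itemize}
\item $\Fil^aD$ is spanned by the $x_l$ with $k_l\geq a$,
\item $\varphi(x_l)=\sum_{l'}g_{ll'}c_{l'}x_{l'-1}$ for a matrix $g$ with $v(g-1)>0$,
\item $v(N^a/a!)>a\lfloor\log_p(h-1)\rfloor$ for $1\leq a<n$.
\end{itemize}
Then $D=D_{\mathrm{st}}(V^*)$ for a semi-stable representation $V$. The reduction of some lattice in $V$ is induced from an unramified twist of the character $\omega_n^{k_0+pk_1+\dots+p^{n-1}k_{n-1}}$ of $G_{\bQ_{p^n}}$.
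\end{theorem}

\begin{corollary}\label{L bound}
If $(p-1)(k-2)>2$ and $v(\cL)<1-\frac k2+\frac{k-1}{p+1}-\lfloor\log_p(k-2)\rfloor$, then $\br V_{k,\cL}\simeq\ind\omega_2^{k-1}$.
\end{corollary}

We now outline the proofs, which do not use the $p$-adic local Langlands correspondence. The periods of $T$ lie in the Fargues--Fontaine ring $B$, which has a Gauss valuation $v_r$ for each $r>0$. So $T$ gives a path of valuations $w_r$ on $D(V)$, and $\varphi$ carries $w_{pr}$ to $w_r$. The Hodge filtration forces periods to vanish on the circle $r=1$, and this bends the path there. For $K=\Qp$, the velocity is proportional to $p\lambda$ before the bend and to $\lambda$ after it, where $\lambda$ lists the elementary divisors of $\varphi$. Horn's inequalities express that these two velocities differ by the Hodge filtration.

The main difficulty is that the valuation of a minor of the period matrix need not be determined by the valuation on $D(V)$. In Section~\ref{Inverting}, we use the Galois action to show that the discrepancy is $O(\log h)$. In Section~\ref{Perturbing}, we match congruences of lattices with perturbations of $\varphi$. Sections~\ref{Confining}, \ref{Filling} and \ref{Computing} prove the three theorems in turn.

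\section{Preliminaries}\label{Preliminaries}

\subsection{Horn's inequalities}

We order the $k$-element subsets of $\{1,\dots,n\}$ by comparing their elements in increasing order, term by term. For $\lambda\in\bR^n$, put $\lambda_I=\sum_{l\in I}\lambda_l$ and $|\lambda|=\sum_l\lambda_l$. For an ordered basis $x=(x_l)$, put $x_I=\bigwedge_{l\in I}x_l$. Among the indices of the non-zero Pl\"ucker coordinates of a $k$-dimensional subspace, there is a least and a greatest. Let $\Omega_{\geq I}(x)$ and $\Omega_{\leq J}(x)$ be the Schubert varieties on which these indices are all $\geq I$, respectively all $\leq J$.

For $0<k<n$, call $(J,I,(I_\tau)_{\tau\in\Sigma_i})$ a \emph{Horn tuple} if $[\Omega_{\leq J}][\Omega_{\geq I}]\prod_\tau[\Omega_{\geq I_\tau}]\neq0$. Over an algebraically closed field, the varieties of a Horn tuple have a common point, whichever bases are used to define them. Conversely, suppose that the first two varieties are defined by one basis and the others by general bases. Then the intersection is proper by Kleiman's theorem \cite{Kle74}, in any characteristic, so it is non-empty only for Horn tuples.

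By Klyachko's theorem (\cite{Kly98}; see also \cite{Ful00}), a family of non-decreasing vectors $(\lambda_i)$ lies in $\widetilde\cH(\mu)$ if and only if, for all $i$ and all Horn tuples,
\begin{align}
p|\lambda_{i+1}|-|\lambda_i|&=\frac{p-1}e\sum_{\tau\in\Sigma_i}|\mu_\tau|,\label{trace}\\
p\lambda_{i+1,J}-\lambda_{i,I}&\geq\frac{p-1}e\sum_{\tau\in\Sigma_i}\mu_{\tau,I_\tau}.\label{Horn}
\end{align}

\begin{lemma}\label{Polytope lemma}
\begin{enumerate}
\item A family of non-decreasing vectors which satisfies \eqref{trace} and \eqref{Horn} up to an error $\Delta$ is within $O(\Delta)$ of $\widetilde\cH(\mu)$.
\item If $\mu$ is regular, then on the relative interior of $\widetilde\cH(\mu)$ each $\lambda_i$ is strictly increasing and all the inequalities \eqref{Horn} are strict.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\epsilon\geq0$, let $\lambda^\epsilon$ be the unique solution of
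\[
p\lambda_{i+1}-\lambda_i=\frac{p-1}e\sum_{\tau\in\Sigma_i}\mu_\tau+\epsilon(1,0,\dots,0,-1)\qquad(i\in\bZ/f).
\]
Each $\lambda^0_i$ is a positive combination of the $\mu_\tau$, and diagonal matrices show that $\lambda^0\in\widetilde\cH(\mu)$. Now (1) is Hoffman's theorem \cite{Hof52}: the distance to a non-empty polyhedron is at most a constant times the largest violation of its defining inequalities, and the constant depends only on their linear parts.

For (2), it is enough to find one point at which all the inequalities are strict. In a Horn tuple we have $I\leq J$ and $I_\tau\leq J$. By regularity, equality in \eqref{Horn} at $\lambda^0$ therefore forces $I=I_\tau=J$. Since $\mathrm{codim}\,\Omega_{\geq J}=\dim\Omega_{\leq J}$, this is a Horn tuple only if $J=\{1,\dots,k\}$. Hence $\lambda^\epsilon$ works for small $\epsilon>0$.
\end{proof}

\subsection{Valuations of periods}

Normalize the valuation of $\mathbb C_p^\flat$ by $v^\flat(p^\flat)=1$. For $r>0$, define
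\[
v_r\Big(\sum_ap^a[y_a]\Big)=\min_a\big(a+rv^\flat(y_a)\big)\quad\text{on }\Ainf[1/p,1/[p^\flat]].
\]
For a compact interval $\cI\subset(0,\infty)$ with rational endpoints, let $B_\cI$ be the completion for $v_\cI=\min_{r\in\cI}v_r$. Let $B=\varprojlim B_\cI$. Fix a uniformizer $\pi$ of $K$, with Eisenstein polynomial $\mathsf E$. Put $u=[\pi^\flat]$, $K_\infty=K(\pi^{1/p^\infty})$ and $t=\log[\varepsilon]$. We use the following facts from \cite{FF18}.
\begin{itemize}
\item Each $v_r$ is multiplicative and Galois invariant, and $v_r\circ\varphi=v_{pr}$. For $y\neq0$, the function $r\mapsto v_r(y)$ is continuous and concave, and is rational at rational $r$.
\item Elements of the rings $B_\cI$ glue, and $B^{\varphi=1}=\Qp$. An isocrystal has the same $\varphi$-equivariant maps to $B$ as to $B^+_{\mathrm{cris}}$.
\item If $1\in\cI$, then $B_\cI\subset B_{\mathrm{dR}}^+$ and $B_\cI\cap\Fil^a=\mathsf E(u)^aB_\cI$. If $\cI\subset(1/p,p)$, then $t/\mathsf E(u)$ is a unit of $B_\cI$.
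\end{itemize}

We have $B\otimes_{\Qp}E=\prod_iB_i$, where $B_i=B\otimes_{K_0,\iota_i}E$, and $\varphi$ maps $B_i$ to $B_{i-1}$. Each $B_i$ is a finite product of domains, which $G_{K_\infty}$ permutes transitively. The valuation $v_r$ extends naturally to each of these domains and to its fraction field. On products and on matrices, $v_r$ denotes the minimum. For a convergent Laurent series with coefficients in $E$, we have, in every factor,
\[
v_r\Big(\sum_aF_au^a\Big)=\min_a\big(v(F_a)+ar/e\big).
\]
In $B_i$, the element $\mathsf E(u)$ is the product of the pairwise comaximal elements $\xi_\tau=u-\tau(\pi)$, for $\tau\in\Sigma_i$, and $v_r(\xi_\tau)=\min(r,1)/e$.

Let $T\subset V$ be a crystalline lattice of weight $\mu$. Then $D_i=\Hom_{\cO_E[G_K]}(T,B_i)$. An element of $D_i$ lies in the step $\Fil_\tau^a$ of the Hodge filtration at $\tau$ exactly when it is divisible by $\xi_\tau^a$. Choose bases of $T$ and of the $D_i$. The \emph{period matrix} $P_i\in M_n(B_i)$ has one row for each basis vector of $D_i$, listing its values on the basis of $T$. Thus
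\[
\varphi(P_i)=\Phi_iP_{i-1},\qquad\sigma(P_i)=P_i\rho(\sigma)\quad(\sigma\in G_K),
\]
where the rows of $\Phi_i$ describe $\varphi:D_i\to D_{i-1}$, and $\rho(\sigma)\in\GL_n(\cO_E)$. By the crystalline and de Rham comparison isomorphisms, $\det P_i$ is a unit times $\prod_{\tau\in\Sigma_i}\xi_\tau^{|\mu_\tau|}$ over any $\cI\subset(1/p,p)$. In particular, $P_i$ is invertible over any interval which does not meet $p^\bZ$. We often omit the index $i$.

An element $\omega\in\bigwedge^kD_i$ is a map $\bigwedge^kT\to B_i$. Let $w_r(\omega)$ be the minimum of $v_r$ on its values. Let $\widetilde w_r$ be the valuation on $\bigwedge^kD_i$ induced by the valuation $w_r$ on $D_i$. Both are compatible with enlarging $E$, and
\[
\widetilde w_r\leq w_r,\qquad w_r\circ\varphi=w_{pr}.
\]
Any two valuations on $D_i$ have a common orthogonal basis. For rational $r$, we may enlarge $E$ so that $w_r$ has an orthonormal basis.

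\begin{lemma}\label{Concavity}
If a non-zero map $y:\bigwedge^kT\to B_i$ is divisible by $\xi_\tau^{m_\tau}$ for every $\tau\in\Sigma_i$, then
\[
r\mapsto v_r(y)-\frac{\min(r,1)}e\sum_\tau m_\tau
\]
is concave. If $y\in\bigwedge^nD_i$ and $m_\tau=|\mu_\tau|$, then this function is affine on $[1/p,p]$.
\end{lemma}
\begin{proof}
The function is $v_r(y/\prod_\tau\xi_\tau^{m_\tau})$, so it is concave. In the second case, the quotient is a unit over every $\cI\subset(1/p,p)$. Galois equivariance shows that it has the same valuation in all factors of $B_i$. So the negative of the function is concave there as well.
\end{proof}

\subsection{Kisin modules}

Let $\cR\subset E[[u]]$ be the ring of series converging on the open unit disc. Let $Q_i$ be the period matrix of a basis of the Kisin module of $T$. We use the following properties; see \cite[\S\S1.2, 2.1]{Kis06} and \cite[Theorem 3.2.2]{Liu07}.
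\begin{itemize}
\item $Q$ has entries in $\Ainf\otimes\cO_E$. It lies in $\GL_n(\widehat\cO_{\mathcal E}^{\mathrm{ur}}\otimes\cO_E)$, where $\cO_{\mathcal E}$ is the $p$-adic completion of $\cO_{K_0}((u))$. For $\sigma\in G_{K_\infty}$ we have $\sigma(Q)=Q\rho(\sigma)$.
\item $\varphi(Q_i)=A_iQ_{i-1}$, where $A_i$ and $\mathsf E^hA_i^{-1}$ have entries in $\cO_E[[u]]$.
\item $\mathfrak t^hQ^{-1}$ has entries in $\Ainf\otimes\cO_E$, for an element $\mathfrak t\in\Ainf$ whose reduction modulo $p$ has valuation $\frac1{p-1}$.
\item $P=YQ$, where $Y\in M_n(\cR)$ and $Y(0)$ is invertible.
\end{itemize}

\begin{lemma}\label{Crude bounds}
Let $r\leq1/h$, and use a $w_r$-orthonormal basis of $D_i$. Then
\[
v_r(Q^{-1})\geq-1,\qquad v_r(Y)\geq-1,\qquad v_{r/p}(Y)\geq-1-h-peh^2/r.
\]
\end{lemma}
\begin{proof}
The first bound holds because $v_r(\mathfrak t)\leq r/(p-1)$. The second follows from $Y=PQ^{-1}$, and it implies $v(Y(0))\geq-1$.

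The matrices $Z_i=Y_i(0)^{-1}Y_i$ satisfy $Z_i(0)=1$ and $Z_{i-1}(u)=A_i(0)^{-1}Z_i(u^p)A_i(u)$. Since $v(A_i(0)^{-1})\geq-h$, induction on $a\geq1$ shows that the coefficient of $u^a$ in $Z_i$ has valuation at least $-h(1+\log_pa)\geq-h-2h\sqrt a$. Minimizing over $a$ gives $v_s(Z_i)\geq-h-eh^2/s$ for all $s>0$. This proves the third bound.
\end{proof}

\section{Inverting the period matrix}\label{Inverting}

Using $w_1$-orthonormal bases, put $\delta(T)=-\min_iv_1(P_i^{-1})\geq0$. By Frobenius, we obtain the same number if we replace $1$ by any $s\in p^\bZ$. Multiplying the periods of $\omega\in\bigwedge^kD_i$ by $\bigwedge^kP_i^{-1}$ recovers its coordinates. Therefore
\begin{equation}\label{Comparison}
\widetilde w_s(\omega)\leq w_s(\omega)\leq\widetilde w_s(\omega)+n\delta(T)\qquad(s\in p^\bZ).
\end{equation}

We shall prove that $\delta(T)=O(\log h)$. This estimate is in the spirit of the bounds of Dwork--Robba \cite{DR80} for solutions of $p$-adic differential equations, with a Galois automorphism in place of the derivation. We first show that a function of moderate growth which is almost invariant is almost constant. Note that $G_K$ acts transitively on the possible choices of $\pi^\flat$, so the element $\sigma$ below exists.

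\begin{lemma}\label{Almost constant}
Let $r=p^{-q}$ with $q\geq0$ an integer, and let $\sigma\in G_K$ satisfy $\sigma(u)=[\varepsilon]^{p^{q+1}}u$. Let $H\geq1$, and let $F=F_1/F_2$ with $F_1,F_2\in\cR$ such that
\[
v_{r/p}(F_1)\geq-H,\qquad v_{r/p}(F_2)\geq-H,\qquad v_r(F_2)\leq H.
\]
Let $c$ be the constant term of the Laurent expansion of $F$ on a thin open annulus adjacent, on either side, to the circle $v(u)=r/e$. Then
\[
v_r(F-c)\geq\min\big\{H,\ v_r(\sigma F-F)-3-\log_p(10eH/r)\big\}.
\]
\end{lemma}
\begin{proof}
We may assume that $v_r(F-c)\leq H$. Since $v(c)\geq v_r(F)\geq-2H$, the series $F_3=F_1-cF_2$ satisfies $v_{r/p}(F_3)\geq-3H$ and $v_r(F_3)\leq2H$. If the term of degree $a$ of a series $G\in\cR$ is dominant at $r$, then $v_{r/p}(G)\leq v_r(G)-ar/2e$. So the dominant terms of $F_2$ and $F_3$ at $r$ have degree at most $10eH/r$.

Shrink the annulus so that $F_2$ and $F_3$ have no zeros on it. Then $F-c=\sum_{a\neq0}c_au^a$ has a single dominant term there. Its degree $a_0$ satisfies $0<|a_0|\leq10eH/r$, so $v(a_0)\leq\log_p(10eH/r)$.

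Put $\eta=[\varepsilon]^{p^{q+1}}-1$. The quotient $([\varepsilon]-1)/\varphi^{-1}([\varepsilon]-1)$ generates $\Fil^1\Ainf$, so $v_s([\varepsilon]-1)=\sum_{l\geq0}\min(1,s/p^l)$. Hence $v_r(\eta)=2+\frac1{p-1}$. Let $s$ be close to $r$ on the chosen side. The identity $\binom al=\frac al\binom{a-1}{l-1}$ gives $(1+\eta)^a-1=a\eta(1+\epsilon_a)$ with $v_s(\epsilon_a)\geq1$. Therefore
\[
v_s(\sigma F-F)=v_s(\eta)+v_s\Big(\sum_aac_au^a\Big)\leq v_s(\eta)+v(a_0)+v_s(F-c).
\]
Now let $s$ tend to $r$.
\end{proof}

\begin{Proposition}\label{Defect}
For every crystalline lattice $T$ with weights in $[0,h]$, we have $\delta(T)=O(\log h)$.
\end{Proposition}
\begin{proof}
Let $r$ be the largest power of $p$ with $r\leq1/h$, and let $\sigma$ be as in Lemma~\ref{Almost constant}. Use a $w_r$-orthonormal basis of $D_i$, and let $P_l$ and $Y_l$ now denote the rows of $P$ and $Y$. We prove by induction on $k$ that the first $k$ rows of $Y$ have a $k\times k$ minor $b$ with $v_r(b)\leq O(\log h)$. For $k=n$, Cramer's rule and Lemma~\ref{Crude bounds} then give the required bound on $P^{-1}=Q^{-1}Y^{-1}$.

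For $k=0$, take $b=1$. Suppose that $b$ has been found for some $k<n$, in a set of columns $S$. Choose $F_1,\dots,F_k$ in the fraction field of $\cR$ so that
\[
z=Y_{k+1}-\sum_{l\leq k}F_lY_l
\]
vanishes in the columns $S$. The other entries of $bz$ are, up to sign, minors of size $k+1$. So it suffices to show that $v_r(z)\leq O(\log h)$.

We have
\[
zQ=P_{k+1}-\sum_lF_lP_l,\qquad\sigma(zQ)\rho(\sigma)^{-1}=P_{k+1}-\sum_l\sigma(F_l)P_l .
\]
Both vectors have valuation at least $v_r(z)$. Subtract them, multiply by $Q^{-1}$, restrict to the columns $S$ and apply Cramer's rule. This gives
\[
v_r(\sigma F_l-F_l)\geq v_r(z)-O(\log h).
\]
Each $bF_l$ is, up to sign, a minor of $Y$. By Lemma~\ref{Crude bounds}, we may therefore apply Lemma~\ref{Almost constant} to $F_l$ with $H=O(h^3)$. We obtain $c_l\in E$ with $v_r(F_l-c_l)\geq\min\{H,v_r(z)-O(\log h)\}$. As the basis is orthonormal,
\[
0\geq v_r\Big(P_{k+1}-\sum_lc_lP_l\Big)=v_r\Big(zQ+\sum_l(F_l-c_l)P_l\Big)\geq\min\{H,\ v_r(z)-O(\log h)\}.
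\]
Since $H>0$, this proves that $v_r(z)\leq O(\log h)$.
\end{proof}

\section{Perturbing Frobenius}\label{Perturbing}

We begin with an approximation lemma of a kind familiar from Kedlaya's slope theory \cite{Ked05}. We include the proof because we need to know that no precision is lost.

\begin{lemma}\label{Gluing}
Let $r>0$ be rational and let $\cI=[r/p,r]$. Let $G\in M_n(B_{[r,r]}\otimes E)$ satisfy $v_r(G-1)>0$. Then there is $X\in\GL_n(B_\cI\otimes E)$ such that $X=G\varphi^{-1}(X)$ over $[r,r]$ and $v_\cI(X-1)\geq v_r(G-1)$.
\end{lemma}
\begin{proof}
We claim that every $y\in B_{[r,r]}$ equals $x-\varphi^{-1}(x)$ for some $x\in B_\cI$ with $v_\cI(x)\geq v_r(y)$. First let $y=p^a[\alpha]$. Solve $\beta^p-\beta=\alpha$, with $v^\flat(\beta)=v^\flat(\alpha)$ if $v^\flat(\alpha)>0$ and $v^\flat(\beta)=v^\flat(\alpha)/p$ otherwise. In both cases, $x=p^a[\beta^p]$ satisfies $v_\cI(x)\geq v_r(y)$. Moreover $x-\varphi^{-1}(x)-y\in py\Ainf$, because $\beta/\alpha$ and $\beta^p/\alpha$ are integral. A general $y$ is a finite sum of such terms of valuation at least $v_r(y)$, plus an error of valuation at least $v_r(y)+1$. The claim follows by iteration. It extends to $B_{[r,r]}\otimes E$ by means of an orthogonal basis of $E/\Qp$.

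Put $X_0=1$, and use the claim to solve $X_{l+1}-\varphi^{-1}(X_{l+1})=(G-1)\varphi^{-1}(X_l)$ for $l\geq0$. Then $v_\cI(X_l)\geq l\,v_r(G-1)$, and $X=\sum_lX_l$ has the required properties.
\end{proof}

Let $g=(g_i)$ be a family of automorphisms of the $D_i$. The operator $\varphi\circ g$ has matrices $g_i\Phi_i$. In the next two propositions, $v(g-1)$ is computed in $w_1$-orthonormal bases.

\begin{Proposition}\label{Forward}
Let $m\geq1$ be an integer, and suppose that $v(g-1)\geq m+\delta(T)$. Then $(D(V),\varphi\circ g,\Fil)$ is the filtered $\varphi$-module of a crystalline lattice $T'$ congruent to $T$ modulo $p^m$.
\end{Proposition}
\begin{proof}
Put $G=P^{-1}gP$, so that $v_1(G-1)\geq m$. Let $\varpi$ be a uniformizer of $E$. By continuity, there is a rational $r\in(1,p)$ with $v_r(G-1)>m-v(\varpi)$. As $P$ is invertible over $[r,r]$, Lemma~\ref{Gluing} provides a matrix $X$. Then $P'=PX$ satisfies
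\[
P'=gP\varphi^{-1}(X)=g\Phi\,\varphi^{-1}(P')\quad\text{over }[r,r].
\]
This equation extends $P'$ to a matrix over $B\otimes E$ with $\varphi(P')=g\Phi P'$.

For $\sigma\in G_K$, the matrix
\[
\rho'(\sigma)=P'^{-1}\sigma(P')=X^{-1}\rho(\sigma)\sigma(X)
\]
has entries in $B_\cI\otimes E$ and is invariant under $\varphi$. So its entries lie in $(B\otimes E)^{\varphi=1}=E$. Thus $\rho'$ is a continuous representation, and the bound on $X-1$ shows that $\rho'\equiv\rho$ modulo $p^m$. The rows of $P'_i$ are $n$ independent crystalline periods of $\rho'$. Hence $\rho'$ is crystalline with Frobenius matrices $g_i\Phi_i$. Since $X$ is invertible over $\cI\ni1$, the Hodge filtration is unchanged.
\end{proof}

The converse is needed only for Theorem~\ref{Sharpness}. For unramified $K$, Berger \cite{Ber04} proved a related statement for Wach modules, with a loss linear in $h$.

\begin{Proposition}\label{Backward}
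There is a constant $C$ with the following property. Let $T\subset V$ and $T'\subset V'$ be crystalline lattices with weights in $[0,h]$ which are congruent modulo $p^m$. Suppose that $m'=m-C\log(h+m)$ is positive. Then the $\varphi$-module $D(V')$ is isomorphic to $(D(V),\varphi\circ g)$ for some $g$ with $v(g-1)\geq m'$.
\end{Proposition}
\begin{proof}
Choose bases of $T$ and $T'$ in which $\rho\equiv\rho'$ modulo $p^m$. Then $Q'Q^{-1}$ is $G_{K_\infty}$-invariant modulo $p^m$, so it is congruent to a matrix over $\cO_E((u))$. Put $\beta=u^{e(h+m)}$. Since $u^e\in(\mathfrak t,p)$, we have $\beta\in(\mathfrak t^h,p^m)$. So $\beta Q'Q^{-1}$ is also congruent to a matrix over $\Ainf\otimes\cO_E$. Hence there is $U\in\beta^{-1}M_n(\cO_E[[u]])$ such that $\beta(Q'-UQ)$ has entries in $p^m\Ainf\otimes\cO_E$.

Let $r=p^{-q}$ be the largest power of $p^f$ with $r\leq1/(h+m)$. Put
\[
F=P'P^{-1},\qquad\widetilde F=Y'UY^{-1}.
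\]
The matrix $P$ is invertible between $r/p$ and $r$. So $\det Y$ has no zeros on the corresponding open annulus, and $\widetilde F$ has a Laurent expansion there. Let $F_0$ be its constant term. It defines a linear map $D'_i\to D_i$ which does not depend on the bases of these spaces.

Let $s\in\{r,r/p\}$, and use bases of $D_i$ and $D_i'$ which are orthonormal at $s$. We have
\[
F-\widetilde F=Y'(Q'-UQ)P^{-1},\qquad\sigma F-F=P'\big(\rho'(\sigma)\rho(\sigma)^{-1}-1\big)P^{-1}.
\]
By Proposition~\ref{Defect}, both matrices have valuation at least $m-O(\log h)$ at $s$. The same then holds for $\sigma\widetilde F-\widetilde F$. The entries of $\widetilde F$ have the denominator $\beta\det Y$, and $v_s(\beta\det Y)\leq O(\log h)$ because $Y^{-1}=QP^{-1}$. By Lemma~\ref{Crude bounds}, we may apply Lemma~\ref{Almost constant} to these entries with $m\leq H=O((h+m)^3)$. It follows that $v_s(F-F_0)\geq m-O(\log(h+m))$. Also $v_s(F^{-1})\geq-\delta(T')$. So, for a suitable $C$, the matrix $F_0$ is invertible and $v_s(F_0^{-1}F-1)\geq m'$.

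Identify $D_i'$ with $D_i$ by $F_0$, and use the same bases for both. Then $v_s(F-1)\geq m'$ in any $w_s$-orthonormal basis, for both values of $s$. Write $\varphi'=\varphi\circ g$. Take a $w_r$-orthonormal basis of $D_i$. Its image under $\varphi$ is a $w_{r/p}$-orthonormal basis of $D_{i-1}$. In these bases, $\varphi(P_i)=P_{i-1}$ and $\varphi(P'_i)=g_iP'_{i-1}$. Therefore
\[
g_i=\varphi(P'_iP_i^{-1})\,(P'_{i-1}P_{i-1}^{-1})^{-1}.
\]
Applying $v_{r/p}$ gives $v(g_i-1)\geq m'$. Finally, conjugate by $\varphi^q$, which preserves each $D_i$ and carries $w_1$ to $w_r$.
\end{proof}

\section{Confining the slopes}\label{Confining}

Let $\lambda_i(T)$ be the non-decreasing list of the valuations of the elementary divisors of $\Phi_i$, computed in $w_1$-orthonormal bases. The following theorem is where Horn's inequalities enter.

\begin{theorem}\label{Elementary divisors}
For every crystalline lattice $T$ of weight $\mu$, the family $(\lambda_i(T))_i$ is within $O(\log h)$ of $\widetilde\cH(\mu)$.
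\end{theorem}
\begin{proof}
Write $\lambda_i=\lambda_i(T)$ and $\Delta=n\delta(T)$, and fix $i$. Since $w_r\circ\varphi=w_{pr}$, the space $D_i$ has
\begin{itemize}
\item a basis $d$, orthogonal for $w_1$ and $w_p$, with $w_p(d_l)-w_1(d_l)=\lambda_{i,l}$,
\item a basis $d'$, orthogonal for $w_{1/p}$ and $w_1$, with $w_1(d'_l)-w_{1/p}(d'_l)=\lambda_{i+1,l}$.
\end{itemize}
For $\tau\in\Sigma_i$, let $y_\tau$ be a basis whose $l$-th vector lies in $\Fil_\tau^{\mu_{\tau,l}}$.

Take a Horn tuple. After enlarging $E$, there is a subspace
\[
W\in\Omega_{\leq J}(d')\cap\Omega_{\geq I}(d)\cap\bigcap_\tau\Omega_{\geq I_\tau}(y_\tau).
\]
Let $\omega$ span its top exterior power. The first two conditions and \eqref{Comparison} give
\begin{align*}
w_{1/p}(\omega)&\geq\widetilde w_{1/p}(\omega)\geq\widetilde w_1(\omega)-\lambda_{i+1,J}\geq w_1(\omega)-\lambda_{i+1,J}-\Delta,\\
w_p(\omega)&\geq\widetilde w_p(\omega)\geq\widetilde w_1(\omega)+\lambda_{i,I}\geq w_1(\omega)+\lambda_{i,I}-\Delta.
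\end{align*}
The other conditions imply that $\omega$ is divisible by $\xi_\tau^{\mu_{\tau,I_\tau}}$ for each $\tau$. Compare the chords over $[1/p,1]$ and $[1,p]$ of the concave function of Lemma~\ref{Concavity}. We get
\[
p\big(w_1(\omega)-w_{1/p}(\omega)\big)-\big(w_p(\omega)-w_1(\omega)\big)\geq\frac{p-1}e\sum_\tau\mu_{\tau,I_\tau}.
\]
So \eqref{Horn} holds up to an error $(p+1)\Delta$.

For $W=D_i$, the last display is an equality by Lemma~\ref{Concavity}. With \eqref{Comparison}, this gives \eqref{trace} up to the same error. We conclude by Lemma~\ref{Polytope lemma}(1) and Proposition~\ref{Defect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Horn bound}]
Put $\lambda=\sum_i\lambda_i(T)$, and let $S_j$ be the sum of the first $j$ entries of $\lambda$. By Theorem~\ref{Elementary divisors}, $\lambda$ is within $O(\log h)$ of $\cH(\mu)$. Consider
\[
\alpha_j(g)=\tr\textstyle\bigwedge^j(g_0\Phi_0\,g_{-1}\Phi_{-1}\cdots g_{1-f}\Phi_{1-f}).
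\]
This is a polynomial of degree $jf$ in the entries of the $g_i$, and $\alpha_j(1)=a_j(T)$. On matrices over $\br\bZ_p$ its valuation is at least $S_j$. This bound is attained: put each $\Phi_i$ in Smith normal form, and choose the $g_i$ to cancel the invertible factors and to project onto the first $j$ coordinates. So $\alpha_j$ has Gauss valuation $S_j$.

Put $R=m+\lceil\delta(T)\rceil=O(m+\log h)$, and substitute $g_i=1+p^Rx_i$. The resulting polynomial $\beta_j(x)$ has Gauss valuation $\Gamma_j\in[S_j,S_j+nfR]$. By Proposition~\ref{Forward}, every $x$ over $\br\bZ_p$ gives a crystalline lattice $T_x$ of weight $\mu$, congruent to $T$ modulo $p^m$, with $a_j(T_x)=\beta_j(x)$.

Suppose that $v(\beta_j(x))=\Gamma_j$ for all $j$. Since $j\mapsto S_j$ is convex, the Newton polygon of $T_x$ then lies between $S_j$ and $S_j+nfR$. So $\nu(T_x)$ is within $O(R)$ of $\lambda$, and hence within $C(m+\log h)$ of $\cH(\mu)$. Any $x$ with general reduction has this property, which proves (1).

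Under the hypothesis of (2), the point $x=0$ does not have this property. So $v(\beta_j(0))>\Gamma_j$ for some $j$. Here $j<n$, because $v(\beta_n(x))=S_n$ for all integral $x$. Scale $\beta_j$ to have Gauss valuation $0$. Its reduction is non-zero and vanishes at the origin, so it is non-constant on some line through the origin. The restriction of $\beta_j$ to a lift of this line has a root in $\br\bZ_p$, by its Newton polygon. This root gives the lattice $T'$.
\end{proof}

\section{Filling the polytope}\label{Filling}

Throughout this section, $p\nmid e$, the weight $\mu$ is regular, and $\nu$ is a rational point in the relative interior of $\cH(\mu)$. A linear map carries the relative interior of a polytope onto that of its image. So we may write $\nu=\sum_i\lambda_i$, where $(\lambda_i)$ is rational and lies in the relative interior of $\widetilde\cH(\mu)$.

We construct a filtered $\varphi$-module. Let $\Lambda_i$ be a free $\cO_E$-module with basis $x_i=(x_{i,l})_l$, and let $D_i=\Lambda_i[1/p]$. Set
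\[
\varphi(x_{i,l})=c_{i,l}\,x_{i-1,l},\qquad\text{where }v(c_{i,l})=\lambda_{i,l}.
\]
For $\tau\in\Sigma_i$, choose bases $y_\tau$ of $\Lambda_i$ whose reductions are general. Let $\Fil^a_\tau$ be spanned by the $y_{\tau,l}$ with $\mu_{\tau,l}\geq a$.

Let $\br W$ be a non-zero proper subspace of $\Lambda_i\otimes\br{\mathbb F}_p$. Let $J$ and $I$ be the greatest and least indices of its non-zero Pl\"ucker coordinates in the basis $x_i$. Let $I_\tau$ be the least such index in the basis $y_\tau$. These form a Horn tuple, because the $y_\tau$ are general. So Lemma~\ref{Polytope lemma}(2) gives
\begin{equation}\label{Stability}
p\lambda_{i+1,J}-\lambda_{i,I}>\frac{p-1}e\sum_{\tau\in\Sigma_i}\mu_{\tau,I_\tau}.
\end{equation}

The slopes of $\varphi^f$ are distinct. Hence a $\varphi$-stable $K_0\otimes E$-submodule of $D$ is spanned by the $x_{i,l}$ with $l$ in some set $J$ independent of $i$. Its reduction has $I=J$, and its Hodge number at $\tau$ is at most $\mu_{\tau,I_\tau}$. Summing \eqref{Stability} and \eqref{trace} over $i$ shows that $D$ is weakly admissible. By \cite{CF00}, we have $D=D(V)$ for a crystalline representation $V$. Let $T$ be any stable lattice in $V$.

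\begin{Proposition}\label{Finding the valuation}
After multiplying all the $\Lambda_i$ by one scalar, the valuation $w_1$ on $D_i$ differs by $O(\log h)$ from the valuation defined by $\Lambda_i$.
\end{Proposition}
\begin{proof}
For $0\leq k\leq n$ and $r\in[1/p,p]$, put
\[
\psi_{k,i}(r)=\min_{|S|=k}\big(w_r(x_{i,S})-\ell_{i,S}(r)\big),\qquad
\ell_{i,S}(r)=\frac{r-1}{p-1}\cdot\begin{cases}p\lambda_{i+1,S}&\text{if }r\leq1,\\ \lambda_{i,S}&\text{if }r\geq1.\end{cases}
\]
This function is concave on $[1/p,1]$ and on $[1,p]$. From $w_r\circ\varphi=w_{pr}$ we get
\[
\psi_{k,i}(p)=\psi_{k,i-1}(1),\qquad\psi_{k,i}(1/p)=\psi_{k,i+1}(1).
\]
We have $\psi_{0,i}=0$. By Lemma~\ref{Concavity} and \eqref{trace}, $\psi_{n,i}$ is affine. So $\psi_{n,i}(1)$ is a proper convex combination of $\psi_{n,i-1}(1)$ and $\psi_{n,i+1}(1)$, and is therefore independent of $i$. Scale the bases so that it is $0$.

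Put $\Delta=n\delta(T)$. Choose a basis $d$ of $\Lambda_i$ which is orthogonal for $w_1$, ordered so that $\theta_{i,l}=w_1(d_l)$ is non-decreasing. The number $\psi_{k,i}(1)$ is the minimum of $w_1$ on $\bigwedge^k\Lambda_i$. So \eqref{Comparison} gives
\begin{equation}\label{Partial sums}
0\leq\psi_{k,i}(1)-(\theta_{i,1}+\dots+\theta_{i,k})\leq\Delta.
\end{equation}

\emph{Claim.} If $0<k<n$ and $\theta_{i,k+1}-\theta_{i,k}>\Delta$, then $\psi_{k,i}(1)>\min\{\psi_{k,i-1}(1),\psi_{k,i+1}(1)\}$.

To prove this, put $\omega=d_1\wedge\dots\wedge d_k$. By \eqref{Comparison}, every other basis vector $d_S$ of $\bigwedge^k\Lambda_i$ has $w_1(d_S)>w_1(\omega)$. In particular, $\psi_{k,i}(1)=w_1(\omega)$. Call $\eta\in\bigwedge^k\Lambda_i$ \emph{leading} if its coefficient of $\omega$ is a unit. By continuity, a leading $\eta$ satisfies $w_r(\eta)=w_r(\omega)$ for all $r$ near $1$.

Let $\br W$ be the span of the reductions of $d_{k+1},\dots,d_n$, and attach $J,I,I_\tau$ to it as above. The corresponding Pl\"ucker coordinates are non-zero. Writing $S^c$ for the complement of $S$, this says that $x_{i,J^c}$, $x_{i,I^c}$ and the $y_{\tau,I_\tau^c}$ are leading. Let $\eta_\tau$ be the multiple of $y_{\tau,I_\tau^c}$ whose coefficient of $\omega$ is $1$.

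Fix $\tau_0\in\Sigma_i$. As $p\nmid e$, the units $\tau(\pi)/\tau_0(\pi)$, for $\tau\in\Sigma_i$, have distinct reductions. So there are polynomials $b_\tau\in\cO_E[u/\tau_0(\pi)]$ with sum $1$ such that $\xi_{\tau'}^{nh}$ divides $b_\tau$ whenever $\tau'\neq\tau$. Put $z=\sum_\tau b_\tau\eta_\tau$. Since $v_1(b_\tau)\geq0$, we have $v_1(z-\omega)>w_1(\omega)$, and so $v_r(z)=w_r(\omega)$ near $r=1$. On the other hand, $z$ is divisible by $\xi_\tau^{\mu_{\tau,I_\tau^c}}$ for every $\tau$. By Lemma~\ref{Concavity}, the slope of $w_r(\omega)$ drops at $r=1$ by at least $\frac1e\sum_\tau\mu_{\tau,I_\tau^c}$.

Near $r=1$, the function $\psi_{k,i}(r)$ is bounded above by both $w_r(\omega)-\ell_{i,J^c}(r)$ and $w_r(\omega)-\ell_{i,I^c}(r)$, with equality at $r=1$. Use the first bound on the left and the second on the right. The slope of $\psi_{k,i}$ then drops at $r=1$ by at least
\[
\frac1e\sum_\tau\mu_{\tau,I_\tau^c}-\frac{p\lambda_{i+1,J^c}-\lambda_{i,I^c}}{p-1}
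=\frac{p\lambda_{i+1,J}-\lambda_{i,I}}{p-1}-\frac1e\sum_\tau\mu_{\tau,I_\tau}>0,
\]
by \eqref{trace} and \eqref{Stability}. Thus $\psi_{k,i}$ is concave on $[1/p,p]$ and is not affine. This proves the claim.

Now choose $(k,i)$ minimizing $\psi_{k,i}(1)+(2\Delta+1)k(n-k)$. If $0<k<n$, then minimality in $k$ gives
\[
\psi_{k+1,i}(1)-2\psi_{k,i}(1)+\psi_{k-1,i}(1)\geq4\Delta+2.
\]
By \eqref{Partial sums}, this implies $\theta_{i,k+1}-\theta_{i,k}>\Delta$, and the claim contradicts minimality in $i$. So $k\in\{0,n\}$, and the minimum is $0$. Therefore $\theta_{i,1}=\psi_{1,i}(1)\geq-n(2\Delta+1)$ for every $i$. Also $\sum_l\theta_{i,l}\leq0$ by \eqref{Partial sums}. With Proposition~\ref{Defect}, this shows that every $\theta_{i,l}$ is $O(\log h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Sharpness}]
Let $T'$ be congruent to $T$ modulo $p^m$, with $m\geq C\log h$. If $C$ is large enough, Propositions~\ref{Backward} and \ref{Finding the valuation} show that the $\varphi$-module of $T'$ is $(D,\varphi\circ g)$, where $v(g-1)>0$ in the bases $x_i$. Since $\lambda_i$ is strictly increasing, the matrix $(c_{i,1}\cdots c_{i,j})^{-1}\bigwedge^j(g_i\Phi_i)$ is integral, and reduces to the projection onto the coordinate $\{1,\dots,j\}$. The product of these matrices over $i$ therefore has trace a unit. Hence $v(a_j(T'))=\nu_1+\dots+\nu_j$.
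\end{proof}

\section{Computing reductions near induced representations}\label{Computing}

For an induced representation, the valuation $w_1$ can be found exactly. We combine this with a version of Proposition~\ref{Forward} which includes monodromy.

\begin{proof}[Proof of Theorem~\ref{Explicit}]
We first treat $g=1$ and $N=0$. Regard the lines $Ex_l$, with weights $k_l$ and $\varphi(x_l)=c_lx_{l-1}$, as a filtered $\varphi$-module of rank one over $\bQ_{p^n}$. It is admissible, because $\sum_lv(c_l)=\sum_lk_l$. The corresponding character $\chi$ is an unramified twist of the product of the $k_l$-th powers of the conjugates of the Lubin--Tate character. So it reduces on inertia to $\omega_n^{\sum_lp^lk_l}$.

Let $z_l\in B_l$ be the period of $x_l$, and put $\lambda_l=v_p(z_l)-v_1(z_l)$, where $v_p$ is the Gauss valuation at $r=p$. Lemma~\ref{Concavity}, in rank one, gives $p\lambda_{l+1}-\lambda_l=(p-1)k_l$. The unique solution of these equations is $\lambda_l=v(c_l)$. But $\varphi(z_l)=c_lz_{l-1}$ also gives $\lambda_l=v(c_l)+v_1(z_{l-1})-v_1(z_l)$. So $v_1(z_l)$ is independent of $l$, and we may scale it to be $0$. By Galois equivariance, it is then $0$ in every factor of $B_l$.

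Let $\rho$ be the representation of $G_{\Qp}$ on the lattice induced from $\cO_E(\chi)$. Its period matrix is $P=(\phi^{l'}(z_l))_{l,l'}$, where $\phi\in G_{\Qp}$ lifts Frobenius. Since $\phi$ permutes the $B_l$ cyclically, $P$ is a monomial matrix in each factor of $B\otimes E$. Hence
\begin{equation}\label{Exact}
v_1(P)=v_1(P^{-1})=0.
\end{equation}

We now treat the general case. Take $\pi=p$. Write $B_{\mathrm{st}}=B_{\mathrm{cris}}[\ell]$, with $\varphi(\ell)=p\ell$, monodromy operator $-d/d\ell$, and $\sigma(\ell)=\ell+c(\sigma)t$, where $c(\sigma)\in\bZ_p$. The image of $\ell$ in $B_{\mathrm{dR}}^+$ is $\log(u/p)$. It is congruent modulo $\Fil^h$ to
\[
\ell_h=\sum_{a=1}^{h-1}\frac{(1-p/u)^a}a\in B.
\]
With $b=\lfloor\log_p(h-1)\rfloor$, we have $v_s(\ell_h)\geq-b$ for $s\leq1$. The hypothesis on $N$ implies that $v_1(\exp(yN)-1)>0$ whenever $v_1(y)\geq-b$.

Let $\Phi$ be the Frobenius matrix of $\rho$, so that $\Phi'=g\Phi$ is that of $D$. In our row convention, $\Phi'N=pN\Phi'$. Put
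\[
G=P^{-1}\exp\big((p\varphi^{-1}(\ell_h)-\ell_h)N\big)\,gP.
\]
By \eqref{Exact}, we have $v_1(G-1)>0$. So $v_r(G-1)>0$ for some rational $r\in(1,p)$. Take $X$ from Lemma~\ref{Gluing}, and put $P_0=\exp(\ell_hN)PX$. Over $[r,r]$ we have
\[
P_0=\exp\big(p\varphi^{-1}(\ell_h)N\big)\,gP\varphi^{-1}(X)=\Phi'\varphi^{-1}(P_0).
\]
So $P_0$ extends to a matrix over $B\otimes E$ with $\varphi(P_0)=\Phi'P_0$, and its entries lie in $B_{\mathrm{cris}}^+\otimes E$. Put $P'=\exp(-\ell N)P_0$. Frobenius and monodromy act on $P'$ as left multiplication by $\Phi'$ and by $N$.

For $\sigma\in G_{\Qp}$, put $y_\sigma=\sigma(\ell_h)-\ell_h-c(\sigma)t$. Then
\[
\rho'(\sigma):=P'^{-1}\sigma(P')=X^{-1}\cdot P^{-1}\exp(y_\sigma N)P\cdot\rho(\sigma)\sigma(X).
\]
The element $y_\sigma$ lies in $\Fil^h$, and $\mathsf E(u)^hP^{-1}$ has entries in $B_\cI\otimes E$. So $\rho'(\sigma)$ has entries in $B_\cI\otimes E$. It is invariant under $\varphi$, so its entries lie in $E$. Since $v_1(t)\geq0$, we have $v_1(y_\sigma)\geq-b$. Therefore $v(\rho'(\sigma)-\rho(\sigma))>0$, and $\rho'$ has the same reduction as $\rho$.

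The rows of $P'$ show that $\rho'$ is semi-stable, with the same $(\varphi,N)$-module as $D$. Finally, $\ell_h-\ell\in\Fil^h$. So $P^{-1}P'=P^{-1}\exp((\ell_h-\ell)N)PX$ and its inverse both have entries in $B_{\mathrm{dR}}^+\otimes E$. Hence the Hodge filtration of $\rho'$ is that of $D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{L bound}]
Put $h=k-1$ and $\alpha=p^{(k-2)/2}$. The filtered module of $V_{k,\cL}$ has a basis $\epsilon_1,\epsilon_2$ with
\[
\varphi(\epsilon_1)=p\alpha\epsilon_1,\qquad\varphi(\epsilon_2)=\alpha\epsilon_2,\qquad N\epsilon_1=\epsilon_2,\qquad\Fil^h=E(\epsilon_1+\cL\epsilon_2).
\]
Take $(k_0,k_1)=(h,0)$. Choose $c_0$ of valuation $h/(p+1)$, and put $c_1=-p^h/c_0$. The hypothesis $(p-1)(k-2)>2$ says that
\[
\kappa:=v(\alpha/c_0)=\frac{k-2}2-\frac{k-1}{p+1}>0.
\]

Put $x_0=\epsilon_1+\cL\epsilon_2$ and $x_1=\varphi(x_0)/c_0$. By Cayley--Hamilton, $\varphi(x_1)=c_1x_0+(p+1)\alpha x_1$. So the only non-zero entry of $g-1$ is $(p+1)\alpha/c_0$, which has valuation $\kappa>0$. Next,
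\[
Nx_0=\epsilon_2=\frac{px_0-(c_0/\alpha)x_1}{(p-1)\cL},\qquad Nx_1=\frac{p\alpha}{c_0}\epsilon_2 .
\]
Thus $v(N)=-v(\cL)-\kappa>\lfloor\log_p(k-2)\rfloor$, and Theorem~\ref{Explicit} applies. Its proof shows that the reduction agrees with that for $g=1$ and $N=0$. The latter representation is $V_{k,0}$, whose reduction is $\ind\omega_2^{k-1}$.
\end{proof}

\begin{remark}
For the weights treated in \cite{CG26}, we have $\lfloor\log_p(k-2)\rfloor=1<\frac{k-1}{p+1}$. So Corollary~\ref{L bound} contains the main theorem of that paper. As $k$ grows, the bound of \cite{BLL23} is asymptotic to $-(\frac12+\frac1{p-1})k$, while ours is asymptotic to $-(\frac12-\frac1{p+1})k$. This is the end of the interval in the conjecture of Bergdall--Pollack \cite{BP} on the distribution of $\cL$-invariants, which An \cite{An} has proved in generic cases.
\end{remark}

\end{document}
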